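\documentclass[a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cov}{\operatorname{covol}}
\newcommand{\per}{\operatorname{per}}

\title[Small sums of roots of unity and small polygons]{Nearly exponential bounds for small sums\\ of roots of unity and for small polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A nonzero sum of distinct $n$-th roots of unity has modulus at least $n^{-n/2}$. For prime $n$, Konyagin and Lev found sums of modulus $\exp(-c\log^2n)$. We close this gap up to logarithmic factors in the exponent: for every large $n$ there is a nonzero sum of modulus at most $\exp(-cn/\log^5n)$. The proof shows that sums with random signs reach every target near the origin with this accuracy.

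The same method applies to convex $n$-gons of unit diameter when $n$ is a power of two. Their largest perimeter and their largest width miss the classical upper bounds by $\exp(-n^{1+o(1)})$, also if the polygons are required to be equilateral.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1986, Myerson \cite{Mye} put the following question to the readers of the \textit{American Mathematical Monthly}:
\begin{quote}
\emph{How small can a sum of roots of unity be?}
\end{quote}
Konyagin and Lev \cite{KL} studied it for sums of distinct roots of prime order, that is, for Fourier coefficients of subsets of $\Z/p\Z$. The quantity of interest is
\[
\sigma(n):=\min\Bigl\{\,|S| \Bigm| S=\sum_{a\in A}e^{2\pi ia/n}\ne0,\ A\subseteq\Z/n\Z\,\Bigr\}.
\]
Taking norms gives $\sigma(n)\ge\exp(-O(n\log n))$. For even $n$ the pigeonhole principle gives a good upper bound, because the negative of a root is again a root, and so a difference of two close sums is a small sum. For a prime $p$ this argument is not available. Konyagin and Lev used a product construction to show $\sigma(p)\le\exp(-\Omega(\log^2p))$, and they left the true order open. We know of no later improvement.

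Our main result is that, for all large $n$,
\begin{equation}\label{eq:main}
\frac1{2^{O(n\log n)}}\le\sigma(n)\le\frac1{2^{\Omega(n/\log^5n)}}.\tag{$*$}
\end{equation}
On a logarithmic scale the two bounds have the same order of growth:
\[
\log\frac1{\sigma(n)}=n^{1+o(1)}.
\]
The new part is the right inequality. We prove it in a form that also prescribes the number of terms (Theorem~\ref{thm:roots}).

A second problem with the same kind of gap goes back to 1922. A convex $n$-gon of diameter $1$ has perimeter at most $2n\sin\frac\pi{2n}$ (Reinhardt \cite{Rei}) and width at most $\cos\frac\pi{2n}$ (Bezdek and Fodor \cite{BF}). These bounds are attained exactly when $n$ is not a power of two. For $n=2^s$, Mossinghoff \cite{Mos} came within $O(n^{-5})$ of the perimeter bound. Bingane \cite{Bin1} came within $O(n^{-6})$ for the perimeter and $O(n^{-4})$ for the width, and went further in \cite{Bin2}. For the perimeter of equilateral polygons, Bingane and Audet \cite{BA} obtained $O(n^{-4})$. To our knowledge, no bound better than $\exp(-O(\log^2n))$ has been proved for any of these deficits. We show that all of them lie between $n^{-n-7}$ and $\exp(-cn/\log^2n)$ (Theorem~\ref{thm:polygons}).

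These problems have a close parallel in the work of Labb\'e, Rote and Ziegler \cite{LRZ} on dissections of a square into an odd number of triangles of almost equal area. There, too, arithmetic forbids an exact solution, and an algebraic gap estimate makes this quantitative. In the other direction, they describe a candidate solution by a sequence of signs, write its failure to close up as a signed sum, and absorb this error by a perturbation. With the Thue--Morse signs they reach $\exp(-\Omega(\log^2n))$. They also argue heuristically \cite[Section~7.6]{LRZ} that a sum with \emph{random} signs should look Gaussian down to exponentially small scales, so that far better signs should exist. We prove the existence statement suggested by this heuristic, up to logarithms, when the terms are powers of a number on the unit circle (Theorem~\ref{thm:powers}). Local limit theorems for such sums are known at every polynomial scale; see Cook and Nguyen \cite{CN}.

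The proof combines several known tools. We bound the characteristic function by distances to integers and split the terms into blocks, as in the method of Hal\'asz \cite{Hal}. This leads to a Gaussian sum over a lattice, which the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS} controls if the lattice has no dense sublattice. To exclude dense sublattices we use the canonical filtration of Stuhler \cite{Stu} and Grayson \cite{Gra}. The main new step shows that an obstruction would have to come from a single integer polynomial of very small Mahler measure, to which Dobrowolski's theorem \cite{Dob} applies. That theorem plays a comparable role in work of Breuillard and Varj\'u \cite{BV} on random polynomials.

Section~\ref{sec:background} collects the tools, and Section~\ref{sec:lower} recalls the lower bounds. In Section~\ref{sec:random} we reduce the existence of good signs to a property of a lattice. We verify this property in Section~\ref{sec:upper} and deduce~\eqref{eq:main}. Section~\ref{sec:polygons} treats the polygons, and Section~\ref{sec:open} lists what remains open.

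\section{Background}\label{sec:background}

Logarithms are natural unless a base is shown. We identify $\C$ with $\R^2$ and write $\ip ab=\operatorname{Re}(a\bar b)$. The distance from $t\in\R$ to $\Z$ is $\|t\|$. Euler's function is $\varphi$, the number of divisors is $\tau$, and $\Phi_q$ is the $q$-th cyclotomic polynomial. Since $q$ has at most $\log_2q$ prime factors, $\varphi(q)\ge q/(1+\log_2q)$.

\subsection{Sign sequences}

\begin{definition}[Closing error]
For $n=2^s\ge4$ and $\zeta=e^{\pi i/n}$, the \emph{closing error} is
\[
\mu(n):=\min_{\eps\in\{\pm1\}^n}\Bigl|\sum_{j=0}^{n-1}\eps_j\zeta^j\Bigr|.
\]
\end{definition}

Averaging the squared modulus over all signs gives $\mu(n)^2\le n$. The choice of signs made in \cite{LRZ} does much better.

\begin{example}
The Thue--Morse signs are the coefficients of $\prod_{r<s}(1-x^{2^r})$. As $|1-\zeta^{2^r}|\le\pi2^{r-s}$, they give
\[
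\mu(n)\le\pi^s\,2^{-s(s+1)/2}=\exp(-\Theta(\log^2n)).
\]
\end{example}

\subsection{Lattices}

A \emph{lattice} is a free abelian group $\Gamma$ of finite rank with a Euclidean norm on $\Gamma\otimes\R$. The covolume of a sublattice is measured in its own span, and the zero lattice has covolume $1$. For a subspace $U\subseteq\Gamma\otimes\Q$ we write $\cov(U)$ for the covolume of $U\cap\Gamma$.

\begin{theorem}[Regev--Stephens-Davidowitz {\cite[Theorem~1.2]{RS}}]\label{thm:RS}
Let $\Gamma$ be a lattice of rank $\ell$ in which every sublattice has covolume at least $1$, and let $t=10(\log\ell+2)$. Then
\[
\sum_{y\in\Gamma\setminus\{0\}}e^{-\pi t^2|y|^2}\le\frac12.
\]
\end{theorem}

For a constant $C>1$ put
\begin{equation}\label{eq:f}
f(U):=\log\cov(U)-\dim U\cdot\log C.
\end{equation}
The following lemma is standard \cite{Stu,Gra}. We include its short proof.

\begin{lemma}\label{lem:canonical}
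Let $V\subseteq\Gamma\otimes\Q$ be a subspace. Among the subspaces of $V$ that minimize $f$, there is one, $R(V)$, that contains all others. If $V'\subseteq V$, then $R(V')\subseteq R(V)$.
\end{lemma}

\begin{proof}
Only finitely many subspaces have covolume below a given bound, so minimizers exist. We claim that
\[
f(U+W)+f(U\cap W)\le f(U)+f(W).
\]
Indeed, $\cov(U)/\cov(U\cap W)$ is the covolume of the projection of $U\cap\Gamma$ along $U\cap W$. Projecting further along $W$ does not increase this covolume, and it yields a full-rank sublattice of the projection of $(U+W)\cap\Gamma$. The latter has covolume $\cov(U+W)/\cov(W)$. The dimension terms cancel, and the claim follows.

Now let $U$ be a minimizer in $V$ and $W$ a minimizer in $V'\subseteq V$. Then $f(U\cap W)\ge f(W)$, so $f(U+W)\le f(U)$, and $U+W$ is a minimizer in $V$. Taking $U$ of largest dimension gives $W\subseteq U$. This proves both statements.
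\end{proof}

\subsection{Mahler measure}

The \emph{Mahler measure} of a nonzero polynomial $P$ is $M(P):=\exp\int_0^1\log|P(e^{2\pi it})|\,dt$. It is multiplicative, it is at least the modulus of the leading coefficient, and it is at most the Euclidean norm $|P|$ of the coefficient vector. We need a slightly weakened form of Dobrowolski's bound.

\begin{theorem}[Dobrowolski \cite{Dob}]\label{thm:Dob}
There is an absolute constant $c_0>0$ with the following property. If $n\ge3$ and $P\in\Z[x]$ is irreducible of degree between $1$ and $n$, then either $\pm P$ is $x$ or a cyclotomic polynomial, or $\log M(P)\ge c_0/\log^3n$.
\end{theorem}

\section{Lower bounds}\label{sec:lower}

The gap estimate that we need is the classical one.

\begin{proposition}\label{prop:lower}
For $n\ge3$ we have $\sigma(n)\ge n^{-n/2}$. For $n=2^s\ge4$ we have $\mu(n)^2\ge n^{2-n}$.
\end{proposition}

\begin{proof}
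Let $S\ne0$ be a sum of at most $n$ roots of unity in a nonreal cyclotomic field of degree $d$. Its norm is a nonzero integer. Two of the $d$ embeddings give modulus $|S|$, and the others give modulus at most $n$. Hence $|S|^2\ge n^{2-d}$. For $\sigma(n)$ we have $d=\varphi(n)\le n$. For $\mu(n)$ we have $d=n$, and the sums are nonzero because $x^n+1$ is irreducible.
\end{proof}

\section{Random signs at exponentially small scales}\label{sec:random}

In Section~\ref{ssec:blocks} we attach a lattice to a list of unit vectors. In Section~\ref{ssec:criterion} we show that a stability property of this lattice yields signed sums very close to any target near the origin.

\subsection{Stable blocks}\label{ssec:blocks}

A \emph{block} is a list $v=(v_0,\dots,v_{\ell-1})$ of complex numbers of modulus $1$. It defines a real linear map $T\colon\C\to\R^\ell$ and its adjoint:
\[
T\xi=(\ip\xi{v_j})_{j<\ell},\qquad T^*p=\sum_{j<\ell}p_jv_j.
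\]
Since $2\ip\xi{v_j}^2=|\xi|^2+\operatorname{Re}(\bar\xi^2v_j^2)$, the eigenvalues of $T^*T$ are
\begin{equation}\label{eq:eigen}
\tfrac12\Bigl(\ell\pm\Bigl|\sum_{j<\ell}v_j^2\Bigr|\Bigr).
\end{equation}
For $\eta>0$ we give $\Z^\ell$ the norm
\begin{equation}\label{eq:norm}
|p|_\eta^2:=|p|^2+\eta^{-2}|T^*p|^2 .
\end{equation}
A vector is short in this norm if it has small entries and is a linear relation among the $v_j$ up to an error of about $\eta$. We write $\cov_\eta$ for covolumes in this norm and $\cov_{\rm E}$ for those in the standard norm. Gram determinants of integer vectors are integers, so $\cov_{\rm E}\ge1$.

Let $\Pi_U$ be the standard orthogonal projection onto the real span $U_\R$ of a subspace $U\subseteq\Q^\ell$, and let $S_U:=T^*\Pi_UT$. This is a positive semidefinite $2\times2$ matrix, and
\begin{equation}\label{eq:SU}
\ip\xi{S_U\xi}=\max_{p\in U_\R,\ |p|\le1}\ip\xi{T^*p}^2 .
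\end{equation}
The identity $\det(I+XY)=\det(I+YX)$, applied in an orthonormal basis of $U_\R$, gives
\begin{equation}\label{eq:det}
\cov_\eta(U)=\cov_{\rm E}(U)\,\det(I+\eta^{-2}S_U)^{1/2}.
\end{equation}
In particular,
\begin{equation}\label{eq:detall}
\cov_\eta(U)\ge\cov_{\rm E}(U)\ge1\qquad\text{and}\qquad\cov_\eta(\Q^\ell)\le1+\ell/\eta^2 .
\end{equation}

\begin{definition}[Stable block]
A block of length $\ell$ is \emph{$C$-stable at scale $\eta$} if the whole space $\Q^\ell$ minimizes the function~\eqref{eq:f} for the norm~\eqref{eq:norm}. Equivalently, $\cov_\eta(U)\ge C^{-r}\cov_\eta(\Q^\ell)$ for every subspace $U$ of codimension $r$.
\end{definition}

The norm \eqref{eq:norm} has Gram matrix $I+\eta^{-2}TT^*$. The inverse matrix defines the dual quadratic form
\begin{equation}\label{eq:Q}
Q(y)=\min_{\xi\in\C}\bigl(|y-T\xi|^2+\eta^2|\xi|^2\bigr).
\end{equation}
To check this, note that the minimum is attained at $\xi=(T^*T+\eta^2I)^{-1}T^*y$, and that
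\[
I-T(T^*T+\eta^2I)^{-1}T^*=(I+\eta^{-2}TT^*)^{-1}.
\]

\begin{lemma}\label{lem:theta}
If the block is $C$-stable at scale $\eta$ and $\beta\ge\beta_0:=100\pi C^2(\log\ell+2)^2$, then
\[
\sum_{y\in\Z^\ell\setminus\{0\}}e^{-\beta Q(y)}\le2^{-\beta/\beta_0}.
\]
\end{lemma}

\begin{proof}
Let $L$ be a primitive sublattice of rank $r$ in $(\Z^\ell,Q)$. Its annihilator $U\subseteq\Q^\ell$ has codimension $r$, and $L$ is dual to the quotient of $(\Z^\ell,|\cdot|_\eta)$ by $U\cap\Z^\ell$. So $L$ has covolume $\cov_\eta(U)/\cov_\eta(\Q^\ell)\ge C^{-r}$. Sublattices that are not primitive have larger covolume. Theorem~\ref{thm:RS}, applied to $(\Z^\ell,C^2Q)$, proves the claim for $\beta=\beta_0$. For larger $\beta$ use $\sum x_i^\lambda\le(\sum x_i)^\lambda$, valid for $x_i\ge0$ and $\lambda\ge1$.
\end{proof}

\subsection{From stability to small sums}\label{ssec:criterion}

A \emph{rotated copy} of a block is obtained by multiplying all its entries by the same number of modulus $1$. Many copies are needed to make up for the logarithmic loss in Theorem~\ref{thm:RS}.

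\begin{proposition}\label{prop:criterion}
Let $n$ exceed a suitable absolute constant, let $C>1$, and let $e^{-n}\le\eta\le1/n$. Suppose that a list $u_1,\dots,u_n$ of complex numbers of modulus $1$ contains $B$ disjoint rotated copies of a block of length $\ell$, where
\begin{enumerate}
\item[(i)] $B\ell\ge n/4$ and $B\ge6000\,C^2\log^2n$,
\item[(ii)] both eigenvalues of $T^*T$ are at least $\ell/4$, and
\item[(iii)] the block is $C$-stable at scale $\eta$.
\end{enumerate}
Then for every $z\in\C$ with $|z|\le n^{1/4}$ there are signs $\eps_j=\pm1$ with $\bigl|\sum_j\eps_ju_j-z\bigr|\le3n\eta$.
\end{proposition}

\begin{proof}
Choose the signs independently and uniformly, and let $X=\sum_j\eps_ju_j$. Put
\[
\chi(\xi):=\prod_{j=1}^n\cos(\pi\ip\xi{u_j}),\qquad\beta:=\frac{\pi^2B}2,\qquad w(\xi):=e^{-\beta\eta^2|\xi|^2}.
\]
We have $\mathbb E\cos(\pi\ip\xi{X-z})=\chi(\xi)\cos(\pi\ip\xi z)$. The Fourier transform of a Gaussian therefore gives
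\begin{equation}\label{eq:fourier}
\mathbb E\exp\Bigl(-\frac{|X-z|^2}{2B\eta^2}\Bigr)=\frac{\pi B\eta^2}2\,J,\qquad
J:=\int_\C w(\xi)\chi(\xi)\cos(\pi\ip\xi z)\,d\xi .
\end{equation}
We bound $J$ from below by splitting the integral at the radius $\rho:=\frac14n^{-1/4}$.

\emph{Small frequencies.} For $|\xi|\le\rho$, all cosines in the integrand are at least $1/\sqrt2$, so the integrand is positive. Consider the smaller disc $|\xi|\le n^{-1/2}$. There $w\ge1/\sqrt2$, and $\chi\ge e^{-\pi^2}$ because $\cos x\ge e^{-x^2}$ for $|x|\le\pi/4$. Hence the small frequencies contribute at least
\begin{equation}\label{eq:small}
\frac{\pi e^{-\pi^2}}{2n}>\frac{8\cdot10^{-5}}n .
\end{equation}

\emph{Large frequencies.} Let $\psi(\xi):=\exp\bigl(-\frac{\pi^2}2\operatorname{dist}(T\xi,\Z^\ell)^2\bigr)$, and let $\gamma_1v,\dots,\gamma_Bv$ be the copies of the block. We use $|\cos\pi t|\le e^{-\pi^2\|t\|^2/2}$ for the terms in these copies, and we bound the other factors by $1$. Together with the inequality of arithmetic and geometric means, this gives
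\[
|\chi(\xi)|\le\prod_{b=1}^B\psi(\bar\gamma_b\xi)\le\frac1B\sum_{b=1}^B\psi(\bar\gamma_b\xi)^B .
\]
The weight $w$ and the region $|\xi|>\rho$ are invariant under rotations. Therefore
\[
\int_{|\xi|>\rho}w|\chi|\le\int_{|\xi|>\rho}w\psi^B\le\sum_{y\in\Z^\ell}\int_{|\xi|>\rho}e^{-\beta(|y-T\xi|^2+\eta^2|\xi|^2)}\,d\xi .
\]
By (i) and (ii),\[
\beta|T\xi|^2\ge\frac{\pi^2B\ell}8|\xi|^2\ge\frac n4|\xi|^2 .
\]
So the term $y=0$ is at most $\frac{4\pi}ne^{-\sqrt n/64}$. For $y\ne0$ we integrate over all of $\C$ and complete the square. By~\eqref{eq:Q}, the result is
\[
e^{-\beta Q(y)}\int_\C e^{-\beta(|T\xi|^2+\eta^2|\xi|^2)}\,d\xi\le\frac{4\pi}n\,e^{-\beta Q(y)}.
\]
Since $\log\ell+2\le2\log n$, condition (i) gives $\beta/\beta_0\ge6000\pi/800>20$. By Lemma~\ref{lem:theta}, the large frequencies contribute at most
\[
\frac{4\pi}n\bigl(e^{-\sqrt n/64}+2^{-20}\bigr)<\frac{2\cdot10^{-5}}n
\]
in absolute value, if $n$ is large.

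Comparing with \eqref{eq:small}, we get $J\ge6\cdot10^{-5}/n$. As $\eta\ge e^{-n}$, the expectation in \eqref{eq:fourier} is at least $e^{-3n}$. Thus some choice of signs has $|X-z|^2\le6nB\eta^2\le6n^2\eta^2$.
\end{proof}

\section{Upper bounds}\label{sec:upper}

We now look for stable blocks. In Section~\ref{ssec:two} a finite symmetry provides them at once. In Section~\ref{ssec:powers} we replace this symmetry by the shift. Section~\ref{ssec:roots} returns to sums of distinct roots.

\subsection{Roots of unity whose order is a power of two}\label{ssec:two}

\begin{theorem}\label{thm:two}
There is a constant $c>0$ such that $\mu(n)\le\exp(-cn/\log^2n)$ for all large $n=2^s$.
\end{theorem}

\begin{proof}
Take $C=e$, let $B$ be the least power of two with $B\ge6000\,e^2\log^2n$, and put $\ell=n/B$ and $\eta=e^{-\ell/4}$. The list $1,\zeta,\dots,\zeta^{n-1}$ consists of $B$ rotated copies of the block $v_j=e^{\pi ij/\ell}$, $0\le j<\ell$. By \eqref{eq:eigen}, both eigenvalues of $T^*T$ equal $\ell/2$.

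Identify $\Q^\ell$ with the field $K=\Q[x]/(x^\ell+1)$. Multiplication by $x$ permutes the coordinates up to sign, and it rotates $T^*p$. It is therefore an isometry of the lattice $(\Z^\ell,|\cdot|_\eta)$, and it preserves the subspace $R(K)$ of Lemma~\ref{lem:canonical}. So $R(K)$ is an ideal, and it equals $0$ or $K$.

For large $n$, \eqref{eq:detall} gives
\[
f(K)\le\log(1+\ell e^{\ell/2})-\ell<0=f(0).
\]
Hence $R(K)=K$, and the block is stable. Proposition~\ref{prop:criterion} with $z=0$ yields $\mu(n)\le3ne^{-\ell/4}$.
\end{proof}

\subsection{Powers of a number on the unit circle}\label{ssec:powers}

For roots of unity of prime order there are no subgroups to serve as blocks. We use consecutive powers of a number $\omega$ instead. This number must keep away from roots of unity of low order.

\begin{definition}[Diophantine number]
Let $A\ge2$. A number $\omega$ with $|\omega|=1$ is \emph{$(A,n)$-Diophantine} if $|\omega^d-1|\ge(Ad)^{-A}$ for all integers $1\le d<n$.
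\end{definition}

\begin{lemma}\label{lem:cyclotomic}
There is a constant $\kappa=\kappa(A)\in(0,1)$ such that $|\Phi_q(\omega)|\ge\kappa^{\varphi(q)}$ for every $(A,n)$-Diophantine $\omega$ and every $q<n$.
\end{lemma}

\begin{proof}
By M\"obius inversion, $\Phi_q(\omega)$ is a product of at most $\tau(q)$ factors $(\omega^d-1)^{\pm1}$ with $d\mid q$. Each of them has modulus at least $(Aq)^{-A}$. Since $\tau(q)\le2\sqrt q$ and $\varphi(q)\ge q/(1+\log_2q)$, the ratio $A\,\tau(q)\log(Aq)/\varphi(q)$ is bounded in terms of $A$.
\end{proof}

Let $V_m$ be the space of rational polynomials of degree less than $m$. The next lemma describes the subspaces that are as close to shift-invariant as possible.

\begin{lemma}\label{lem:shift}
Let $R\subset\Q[x]$ be a subspace of finite dimension $m\ge1$. Then $\dim(R+xR)\ge m+1$. If equality holds, then $R=D\cdot V_m$ for some polynomial $D$.
\end{lemma}

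\begin{proof}
If $P\in R$ has maximal degree, then $xP\notin R$. This proves the inequality.

For the case of equality we use induction on $m$; the case $m=1$ is clear. Let $m\ge2$. The space $R':=\{P\in R\mid xP\in R\}$ satisfies $xR'=R\cap xR$, so it has dimension $m-1$. The space $R'+xR'$ lies in $R$ and has dimension at least $m$, so it equals $R$. By induction $R'=D\cdot V_{m-1}$, and hence $R=D\cdot V_m$.
\end{proof}

We come to the central result of the paper.

\begin{theorem}[Signed sums of powers]\label{thm:powers}
For every $A\ge2$ there are $c>0$ and $n_0$ with the following property. If $n\ge n_0$, if $\omega$ is $(A,n)$-Diophantine, and if $|z|\le n^{1/4}$, then there are signs $\eps_j=\pm1$ with
\[
\Bigl|\sum_{j=0}^{n-1}\eps_j\omega^j-z\Bigr|\le\exp\Bigl(-\frac{cn}{\log^5n}\Bigr).
\]
\end{theorem}

\begin{proof}
With $\kappa$ from Lemma~\ref{lem:cyclotomic}, put
\[
C:=\frac{33}{\kappa^2},\qquad B:=\lceil6000\,C^2\log^2n\rceil,\qquad\ell_0:=\Bigl\lfloor\frac n{2B}\Bigr\rfloor,
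\]
\[
\eta:=\exp\Bigl(-\frac{c_1n}{\log^5n}\Bigr),\qquad H:=\log\Bigl(1+\frac n{\eta^2}\Bigr).
\]
The number $\ell_0$ has order $n/\log^2n$, and $H\le3c_1n/\log^5n$ for large $n$. We choose $c_1=c_1(A)>0$ so small that, for large $n$,
\begin{equation}\label{eq:H}
H\le\frac{\ell_0}2,\qquad\frac{2H}{\ell_0}<\frac{c_0}{\log^3n},\qquad H<\frac n{1+\log_2n}.
\end{equation}

For $\ell_0\le\ell\le2\ell_0$, the list $1,\omega,\dots,\omega^{n-1}$ contains $B$ disjoint rotated copies of the block $(1,\omega,\dots,\omega^{\ell-1})$, and condition (i) of Proposition~\ref{prop:criterion} holds. We identify $\Q^\ell$ with $V_\ell$, so that $T^*P=P(\omega)$. Every sum $\sum_{j<m}\omega^{2j}$ has modulus at most $2/|1-\omega^2|\le2(2A)^A$. By \eqref{eq:eigen} it follows, for large $n$, that
\begin{equation}\label{eq:spread}
\text{both eigenvalues of $S_{V_m}$ are at least $m/4$ whenever $m\ge\ell_0/2$.}
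\end{equation}
In particular, condition (ii) holds. It remains to find one $\ell$ in this range for which the block is $C$-stable at scale $\eta$. Then Proposition~\ref{prop:criterion} gives the accuracy $3n\eta$, and the theorem follows with $c=c_1/2$.

\emph{Step 1: The obstruction has small codimension.}
The norm $|P|_\eta^2=|P|^2+\eta^{-2}|P(\omega)|^2$ does not depend on $\ell$. Let $R_\ell:=R(V_\ell)$ be the subspace from Lemma~\ref{lem:canonical}, and let $r_\ell$ be its codimension in $V_\ell$. The block is stable if $r_\ell=0$. From $f(R_\ell)\le f(V_\ell)$ and \eqref{eq:detall} we get
\begin{equation}\label{eq:destab}
C^{r_\ell}\cov_\eta(R_\ell)\le\cov_\eta(V_\ell)\le1+\ell/\eta^2\le e^H .
\end{equation}
Since $C\ge e$ and $\cov_\eta(R_\ell)\ge1$, this gives $r_\ell\le H\le\ell_0/2$. In particular $R_\ell\ne0$.

\emph{Step 2: The obstruction is generated by one polynomial.}
As $|\omega|=1$, multiplication by $x$ is an isometry from $V_\ell\cap\Z[x]$ onto $xV_\ell\cap\Z[x]$. So $R(xV_\ell)=xR_\ell$. Both $V_\ell$ and $xV_\ell$ lie in $V_{\ell+1}$, and Lemma~\ref{lem:canonical} gives
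\[
R_\ell+xR_\ell\subseteq R_{\ell+1}.
\]
By Lemma~\ref{lem:shift}, $r_{\ell+1}\le r_\ell$. The codimension starts at a value of at most $\ell_0/2$, so it cannot drop in each of the $\ell_0$ steps from $\ell_0$ to $2\ell_0$. Fix $\ell\in[\ell_0,2\ell_0)$ with $r_{\ell+1}=r_\ell$, and write $r:=r_\ell$ and $m:=\ell-r\ge\ell/2$. The equality case of Lemma~\ref{lem:shift} applies, and
\[
R_\ell=D\cdot V_m,\qquad\deg D\le r .
\]
We scale $D$ to be a primitive integer polynomial. By Gauss's lemma, $D,xD,\dots,x^{m-1}D$ is a basis of the lattice $R_\ell\cap\Z[x]$.

\emph{Step 3: This polynomial is cyclotomic.}
Apply Gram--Schmidt orthogonalization to this basis, in the standard norm. Each resulting vector has the form $DG$ with a monic real polynomial $G$. Its norm is at least $M(DG)\ge M(D)$. Hence, by \eqref{eq:detall} and \eqref{eq:destab},
\[
M(D)^m\le\cov_{\rm E}(R_\ell)\le e^H .
\]
Thus $\log M(D)\le2H/\ell_0<c_0/\log^3n$. By Theorem~\ref{thm:Dob}, $D$ is, up to sign, a product of a power of $x$ and cyclotomic polynomials $\Phi_q$. Each of these has $\varphi(q)\le r\le H$, so $q<n$ by the last inequality in \eqref{eq:H}. All roots of $D$ have modulus at most $1$. Using Lemma~\ref{lem:cyclotomic}, we conclude that
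\begin{equation}\label{eq:D}
|D(\omega)|\ge\kappa^r\qquad\text{and}\qquad\max_{|x|=1}|D(x)|\le2^r .
\end{equation}

\emph{Step 4: There is no obstruction.}
For a real polynomial $G$ of degree less than $m$, Parseval's identity and \eqref{eq:D} give $|DG|\le2^r|G|$. Moreover,
\[
\ip\xi{D(\omega)G(\omega)}=\ip{\xi'}{G(\omega)}\qquad\text{with }\xi':=\xi\,\overline{D(\omega)} .
\]
From \eqref{eq:SU}, \eqref{eq:spread} and \eqref{eq:D} we obtain
\[
\ip\xi{S_{R_\ell}\xi}\ge4^{-r}\ip{\xi'}{S_{V_m}\xi'}\ge\Bigl(\frac{\kappa^2}4\Bigr)^r\frac\ell8\,|\xi|^2 .
\]
Formula \eqref{eq:det} now shows that
\[
\cov_\eta(R_\ell)\ge1+\Bigl(\frac{\kappa^2}4\Bigr)^r\frac\ell{8\eta^2}\ge\frac18\Bigl(\frac{\kappa^2}4\Bigr)^r\Bigl(1+\frac\ell{\eta^2}\Bigr).
\]
We insert this into \eqref{eq:destab} and find $(33/4)^r\le8$. Hence $r=0$, and the block is stable.
\end{proof}

\subsection{Sums of distinct roots of unity}\label{ssec:roots}

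The order in which we list the roots is at our disposal, so we may choose a convenient generator.

\begin{lemma}\label{lem:generator}
For every large $n$ there is a primitive $n$-th root of unity $\omega$ with $|\omega^d-1|\ge(3d)^{-4}$ for all $1\le d<n$.
\end{lemma}

\begin{proof}
The number $g=(\sqrt5-1)/2$ satisfies $\|dg\|\ge1/(3d)$ for all $d\ge1$. By inclusion--exclusion, an interval of length $\sqrt n$ contains at least $\varphi(n)/\sqrt n-\tau(n)$ integers coprime to $n$. This is positive for large $n$, as $\tau(n)=n^{o(1)}$. So there is an $a$ coprime to $n$ with $|a/n-g|\le n^{-1/2}$.

Let $\omega=e^{2\pi ia/n}$, so that $|\omega^d-1|\ge\|da/n\|$. If $3d\le n^{1/4}$, then $\|da/n\|\ge\frac1{3d}-\frac d{\sqrt n}\ge\frac2{9d}$. For the remaining $d<n$ we have $\|da/n\|\ge1/n\ge(3d)^{-4}$.
\end{proof}

\begin{theorem}[Small sums with a given number of terms]\label{thm:roots}
There are absolute constants $c>0$ and $k_0$ such that, whenever $k_0\le k\le n/2$, some sum $S$ of exactly $k$ distinct $n$-th roots of unity satisfies
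\[
0<|S|\le\exp\Bigl(-\frac{ck}{\log^5k}\Bigr).
\]
\end{theorem}

\begin{proof}
Take $\omega$ from Lemma~\ref{lem:generator}. For each $0\le j<k$ we select the root $\omega^{2j}$ if $\eps_j=1$, and the root $\omega^{2j+1}$ if $\eps_j=-1$. These $k$ roots are distinct, and their sum is
\[
S=\frac{1-\omega}2\Bigl(\sum_{j<k}\eps_j\omega^{2j}-z_0\Bigr),\qquad z_0:=-\frac{1+\omega}{1-\omega}\sum_{j<k}\omega^{2j}.
\]
Here $|z_0|\le4/(|1-\omega|\,|1-\omega^2|)$ is bounded by an absolute constant.

The number $\omega^2$ is $(6,k)$-Diophantine. Let $\delta$ be the accuracy that Theorem~\ref{thm:powers} provides for $k$ terms and $A=6$. We apply that theorem with the target $z=z_0+2\delta$. For the resulting signs, the expression in parentheses has modulus between $\delta$ and $3\delta$. So $0<|S|\le3\delta$, and the factor $3$ is absorbed by decreasing $c$.
\end{proof}

Taking $k=\lfloor n/2\rfloor$ and recalling Proposition~\ref{prop:lower}, we obtain \eqref{eq:main}.

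\begin{corollary}
For all large $n$, and in particular for all large primes,
\[
n^{-n/2}\le\sigma(n)\le\exp(-cn/\log^5n).
\]
\end{corollary}

\section{Small polygons with $2^s$ sides}\label{sec:polygons}

In this section $n=2^s\ge4$ and $\zeta=e^{\pi i/n}$. We show that the closing error $\mu(n)$ controls the extremal polygons from both sides. The description of nearly optimal polygons by signs is not new. It is implicit in \cite{Rei}, and it underlies the computations in \cite{Bin2} and the zonogon method of Mulansky and Potschka \cite{MP}.

\begin{definition}[Small polygon, deficits]
A \emph{small} $n$-gon is a convex $n$-gon $P$ of diameter $1$. Its \emph{perimeter deficit} is $2n\sin\frac\pi{2n}-\per(P)$, and its \emph{width deficit} is $\cos\frac\pi{2n}-\operatorname{width}(P)$.
\end{definition}

\subsection{From polygons to signs}

\begin{proposition}\label{prop:polylower}
Every small $n$-gon has perimeter deficit at least $\mu(n)^2/(16n^6)$ and width deficit at least $\mu(n)^2/(64n^6)$.
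\end{proposition}

\begin{proof}
Let $\Delta$ be the perimeter deficit of $P$. The difference body $Z=P-P$ is a centrally symmetric polygon in the unit disc. It has at most $2n$ vertices, and $\per(Z)=2\per(P)$.

List half of its vertices consecutively as $z_0,z_1,\dots$. Let $t_j$ be the exterior angle at $z_j$, and let $b_j$ be the unit vector that bisects the normal cone at $z_j$. If there are fewer than $n$ entries, pad the list with terms that have $t_j=0$. Then $\sum_{j<n}t_j=\pi$. Integrating the support function of $Z$ over these normal cones gives, by Cauchy's formula,
\[
\per(P)=\sum_{j<n}h(t_j)\ip{z_j}{b_j},\qquad h(t):=2\sin\frac t2 .
\]
Put $\theta=\pi/n$. On $[0,\pi]$ we have $-h''(u)\ge u/(2\pi)$. So Taylor's formula yields
\[
h(\theta)+h'(\theta)(t-\theta)-h(t)\ge\frac{(t-\theta)^2(t+2\theta)}{12\pi}\ge\frac{(t-\theta)^2}{6n}.
\]
Also $1-\ip{z_j}{b_j}\ge\frac12|z_j-b_j|^2$, because $|z_j|\le1$. Summing over $j$, we get
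\begin{equation}\label{eq:stability}
\Delta\ge\frac1{6n}\sum_{j<n}(t_j-\theta)^2+\frac12\sum_{j<n}h(t_j)\,|z_j-b_j|^2 .
\end{equation}

Since $\mu(n)^2\le n$, we may assume $\Delta\le1/(3n^3)$. Then \eqref{eq:stability} forces $t_j\ge\theta/2$ for all $j$. Thus $h(t_j)\ge1/n$ and $|z_j-b_j|\le\sqrt{2n\Delta}$. Rotate the plane so that $b_0=1$. The angle from $b_j$ to $b_{j+1}$ is $(t_j+t_{j+1})/2$, so
\[
|b_j-\zeta^j|\le\sum_{i<n}|t_i-\theta|\le n\sqrt{6\Delta}.
\]
With $z_n:=-z_0$, it follows that $|z_j-\zeta^j|\le4n\sqrt\Delta$ for $0\le j\le n$.

As all $t_j$ are positive, $Z$ has exactly $2n$ edges. Hence no two edges of $P$ are parallel, and the edge vectors of $P$ are $\eps_j(z_{j+1}-z_j)$, $0\le j<n$, for suitable signs $\eps_j$. They add up to zero. Therefore
\[
\frac2n\,\mu(n)\le|\zeta-1|\,\Bigl|\sum_{j<n}\eps_j\zeta^j\Bigr|\le8n^2\sqrt\Delta,
\]
which is the first claim.

If $P$ has width $W$, then $Z$ contains a disc of radius $W$. Among the convex polygons with at most $2n$ sides that contain a given disc, the circumscribed regular $2n$-gon has the smallest perimeter. So $\per(P)\ge2nW\tan\frac\pi{2n}$. Consequently, $\Delta$ is at most $2n\tan\frac\pi{2n}\le4$ times the width deficit.
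\end{proof}

\subsection{From signs to polygons}

As in \cite{LRZ}, a small closing error can be absorbed by a perturbation of the same order.

\begin{proposition}\label{prop:polyupper}
For large $n$ there is an equilateral small $n$-gon whose perimeter deficit and width deficit are both $O(\mu(n)/n)$.
\end{proposition}

\begin{proof}
Choose optimal signs, and put $u_j=\eps_j\zeta^j$ and $\alpha=\sum_ju_j$. By Theorem~\ref{thm:two}, $|\alpha|=\mu(n)=o(1/n)$. The vectors $u_0=\pm1$ and $u_{n/2}=\pm i$ are orthogonal. By the inverse function theorem, we can rotate these two vectors by angles $O(|\alpha|)$ so that their sum changes by exactly $-\alpha$. The implied constant is absolute.

We obtain unit vectors $u_0',\dots,u_{n-1}'$ with sum zero, no two of which are parallel. Ordered by argument, they are the edges of an equilateral convex $n$-gon. Its width in the direction of a unit vector $\xi$ is
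\[
\frac12\sum_j|\ip\xi{u_j'}|=\frac12\sum_j|\ip\xi{\zeta^j}|+O(|\alpha|).
\]
The main term on the right is the support function of a regular $2n$-gon with side length $1$. It ranges between $N\cos\frac\pi{2n}$ and $N$, where $N=1/(2\sin\frac\pi{2n})\ge n/\pi$. So our polygon has perimeter $n$, diameter $N+O(|\alpha|)$, and width $N\cos\frac\pi{2n}+O(|\alpha|)$. Scaling it to diameter $1$ proves the claim.
\end{proof}

We combine Propositions~\ref{prop:lower} and~\ref{prop:polylower} for the lower bound, and Theorem~\ref{thm:two} and Proposition~\ref{prop:polyupper} for the upper bound.

\begin{theorem}[Deficits of optimal small polygons]\label{thm:polygons}
Let $n$ be a large power of two. Every small $n$-gon has perimeter deficit and width deficit at least $n^{-n-7}$. There is an equilateral small $n$-gon for which both deficits are at most $\exp(-cn/\log^2n)$, where $c>0$ is an absolute constant. In particular, each of the two optimal deficits is $\exp(-n^{1+o(1)})$, with or without the requirement of equal sides.
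\end{theorem}

\section{The remaining logarithms}\label{sec:open}

We have determined $\log(1/\sigma(n))$ and $\log(1/\mu(n))$ up to powers of $\log n$, but not up to constant factors. There are $2^n$ choices of signs, so the heuristic of \cite{LRZ} suggests that $\log(1/\mu(n))$ has order $n$, and likewise $\log(1/\sigma(n))$ for prime $n$. We have not proved this.

In Theorem~\ref{thm:powers}, two logarithms come from the reverse Minkowski theorem and three from Dobrowolski's theorem. If Lehmer's conjecture holds, that is, if $c_0/\log^3n$ in Theorem~\ref{thm:Dob} can be replaced by a positive constant, then the same proof gives the exponent $cn/\log^2n$.

Our proofs show that good signs exist, but they give no fast way to find them, and they do not identify the optimal polygons. They also do not address Myerson's question in the range where the number of terms is fixed and $n$ tends to infinity.

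\end{document}
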